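\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{fact}{Fact}
\newcommand{\Id}{\mathbf{I}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dfc}{\operatorname{def}}
\newcommand{\Cs}{C_{\mathrm{sum}}}

\begin{document}

\title{Uplink Multicell Processing with One Limited Backhaul Link Has Uncomputable Sum Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper considers the Gaussian uplink in which base-stations reach a central processor over digital backhaul links of finite capacity. The sum capacity of this model is known to within a constant number of bits per cell, and its exact value has been an open problem. This paper proves that no algorithm can compute it. There is a universal constant $\delta>0$ such that it is undecidable whether the sum capacity is $\frac13$ bit per transmit antenna or at most $\frac13-\delta$ bit. This holds with a fixed number of multi-antenna users and only two base-stations, one of which has unlimited backhaul. It also holds when all terminals have a single antenna, whether the backhaul capacities are given or are allocated optimally under a total constraint. Consequently, the known gap, which is linear in the number of cells, has the best order that any computable formula can attain. The proof rests on two inequalities that hold for arbitrary codes at every block length. The first shows that a base-station which wastes none of its backhaul can convey almost nothing about a crowd of weak users. The second shows that codewords which align almost perfectly must occupy a common linear subspace.
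\end{abstract}

\section{Introduction}

In uplink multicell processing, the base-stations of a cellular network act as relays. Each of them describes its received signal over a backhaul link, and a central processor decodes all users from these descriptions. With unlimited backhaul the network is a Gaussian multiple-access channel, whose sum capacity is the value of a small convex program. With limited backhaul, only bounds are known in general.

Zhou and Yu \cite{ZY} list the capacity of this model as an open problem, and they stress that a useful answer must be one that can be evaluated. Their per-base-station successive interference cancellation scheme has explicit rates, and it comes within $L-\frac12$ bits of the sum capacity of an $L$-cell Wyner model with weak interference. They also study how a total backhaul budget should be divided. This paper asks how far such a program can go. Is there a formula, however complicated, that gives the sum capacity exactly? Failing that, is there one whose error per cell can be made small? The answer to both questions is no.

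\subsection{Related Work}

Compress-and-forward for this model was studied by Sanderovich et al.\ \cite{SSPS}. The results of \cite{ADT,NNC} for general relay networks show that it comes within a gap of the cut-set bound that is linear in the number of nodes. Ganguly, Hong and Kim \cite{GHK} sharpen this gap. For $L$ single-antenna users and $L$ single-antenna base-stations, their bound on the sum-rate gap is $L/2$ bits. Exact results are available under restrictions on the code, such as Gaussian inputs with compress-and-forward \cite{ZXYC}, or base-stations that do not know the codebooks \cite{AZCS}. Without such restrictions, a base-station may also decode messages or functions of messages \cite{NG}.

On the converse side, the cut-set bound is known to be loose for Gaussian relay networks \cite{WO}. Stronger bounds have been obtained by reverse hypercontractivity \cite{LO} and, recently, for networks with two relays \cite{GLL}. Combined with an argument of Courtade and \"Ozg\"ur \cite{CO}, the looseness implies that a linear gap \emph{to the cut-set bound} cannot be avoided. This leaves open the possibility of a better benchmark.

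Undecidability is known for exact solvability questions in network coding with several destinations \cite{Li,KY}, and uncomputability is known for channels with memory \cite{BSP}. Related questions for quantum channels are treated in \cite{BMZ}. These results do not cover the uplink, which is memoryless and Gaussian, and has a single destination.

The source of undecidability used here is the theorem $\mathrm{MIP}^*=\mathrm{RE}$ \cite{JNVWY}, in the form for graph colouring proved by Culf and Mastel \cite{CM}. Several other ideas are borrowed. Lemma~\ref{lem:rhc} is due to Liu and \"Ozg\"ur \cite{LO}. Lemma~\ref{lem:rigid} starts from the projection identity behind the Blachman--Stam inequality \cite{Bla}, whose near-equality case has been studied through additive approximation in \cite{JB}. Expanders are used to enforce consistency as in \cite{PY}, and the use of mutually inequivalent expanding representations is close in spirit to \cite{Pis}.

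\subsection{Main Results}

The main result, Theorem~\ref{thm:main}, turns any Turing machine into an uplink network. If the machine halts, every transmit antenna can deliver $\frac13$ bit per channel use, and each base-station needs only to decode locally and forward. If it does not halt, every code falls short by a fixed fraction.

The result holds with two base-stations and a single limited link. This is the smallest possible number of base-stations, because with only one the sum capacity is the minimum of the backhaul capacity and the multiple-access sum capacity. The result also holds for the single-antenna model of \cite{ZY}, with or without optimization of the backhaul allocation.

The construction works as follows. One base-station hears a large number of users in groups of three, and it is fully used only if each group fills its signal space. The other base-station hears one further user, together with weak interference from all the rest. It is fully used only if this interference aligns in one third of its signal space. For linear schemes, the two demands form a problem about subspaces, which is undecidable.

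The main difficulty is to show that nonlinear codes do no better. A base-station need not avoid interference. It can quantize the interference, or forward a modulo sum, and leave the cancellation to the central processor. Lemma~\ref{lem:weak} rules out all such strategies. Further, signals can align on lattices or digit levels instead of subspaces. Lemma~\ref{lem:rigid} rules this out, with constants that do not depend on the block length.

\subsection{Organization of the Paper}

Section~II gives the channel model. Section~III states the main theorem, constructs the network and proves achievability. Section~IV proves the converse. Section~V draws the consequences for capacity bounds, and Section~VI concludes.

\section{Channel Model}

The vector of all received signals is $\mathbf Y=\mathbf H\mathbf X+\mathbf Z$, where $\mathbf H$ is a fixed real matrix known to all nodes, and the noises are independent $\mathcal N(0,1)$ across antennas and time. Each user has an independent uniform message and an average power constraint on the total over its antennas. In a code of length $n$, base-station $j$ maps its $n$ observations to an index with at most $2^{nC_j}$ values. The map is arbitrary and may depend on the codebooks. The central processor decodes all messages from the indices. The sum capacity $\Cs$ is the supremum of the sum rates achievable with vanishing error probability.

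Three settings are considered.
\begin{itemize}
\item[(A)] There are $L$ users and $L$ base-stations, each with one antenna, and $C_1,\dots,C_L$ are given. This is the model of \cite{ZY}.
\item[(B)] The terminals are as in (A), but only the total $\sum_jC_j$ is given, and its allocation is part of the code design.
\item[(C)] There are two multi-antenna base-stations and a number of multi-antenna users. One backhaul link is unlimited. This is a Gaussian multiple-access channel with a single out-of-band relay.
\end{itemize}
The total number of transmit antennas is denoted by $T$, so $T=L$ in (A) and (B).

Logarithms are natural unless bits are specified. For a square matrix, $\tr$ is the trace \emph{divided by the dimension}. The norms $\|A\|_1=\tr(A^{\mathsf T}A)^{1/2}$ and $\|A\|_2=(\tr A^{\mathsf T}A)^{1/2}$ are normalized accordingly, so $\|A\|_1\le\|A\|_2$. A projection is always an orthogonal projection. For a symmetric matrix $A$, let $[A]$ be the projection onto its eigenspaces with eigenvalues at least $\frac12$. By the Hoffman--Wielandt inequality,
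\begin{equation}\label{eq:round}
\|A-[A]\|_2\le\|A-P\|_2\quad\text{for every projection }P.
\end{equation}
The notation $O(\cdot)$ hides only absolute constants. In particular, they do not depend on the block length or on the number of users or antennas.

\section{Uncomputability of the Sum Capacity}

\begin{theo}\label{thm:main}
There are an integer $K$, a constant $\delta>0$, and an algorithm that maps each Turing machine to a network in each of the settings (A), (B) and (C), such that:
\begin{enumerate}
\item if the machine halts, then $\Cs=\frac13T$ bits;
\item if it does not halt, then $\Cs\le(\frac13-\delta)T$ bits.
\end{enumerate}
All gains, powers and finite backhaul capacities are rational. In (C) there are exactly $K+1$ users. In (A) and (B), each user is heard by at most two base-stations and each base-station hears at most $K+1$ users.
\end{theo}

\subsection{An Undecidable Subspace Problem}

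Let $(A_{j1},A_{j2},A_{j3})$, $j=1,\dots,J$, be triples of $N\times N$ signed permutation matrices. They act on $\R^N\otimes\R^d$ through the first factor. The \emph{defect} of a projection $P$ on this space is
\begin{equation}
\dfc(P)=\max_j\Big\|\sum_{i=1}^3A_{ji}PA_{ji}^{\mathsf T}-\Id\Big\|_2 .
\end{equation}
Call $P$ \emph{split} if $P=\bigoplus_{a=1}^NP_a$, where each $P_a$ is a projection of rank $d/3$ on $\R^d$.

Three published results are needed. An \emph{operator colouring} of a multigraph assigns to each vertex $x$ three projections $F_{x,c}$, $c\in\mathbb Z_3$, with sum $\Id$. All of them act on one finite-dimensional complex space. Its \emph{error} is the average of $\sum_c\tr(F_{x,c}F_{y,c})$ over the edges $xy$.

\begin{fact}[Culf and Mastel \cite{CM}]\label{fact:cm}
There are a constant $\eta_1>0$ and an algorithm that maps each Turing machine to a finite multigraph with the following property. If the machine halts, there are operator colourings with arbitrarily small error. Otherwise every operator colouring has error at least $\eta_1$.
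\end{fact}

This is the hardness of gapped entangled 3-colouring in the assignment model \cite[Sec.~8]{CM}. The succinct instance is written out in full, and its edge probabilities are represented by multiplicities.

\begin{fact}[Expanders \cite{HLW}]\label{fact:exp}
There are constants $D$ and $c_1>0$ such that every nonempty finite set has permutations $\sigma_1,\dots,\sigma_D$ satisfying
\[
\sum_{l,a}|y_a-y_{\sigma_l(a)}|^2\ge c_1\sum_a|y_a-\bar y|^2
\]
for all vectors $y_a$ indexed by the set, where $\bar y$ is their mean.
\end{fact}

Such permutations can be found by exhaustive search.

\begin{fact}[Property (T) \cite{BHV}]\label{fact:T}
Let $g_1,\dots,g_6$ be the elementary generators of $\mathrm{SL}_3(\mathbb Z)$. There is a constant $c_2>0$ such that $\sum_l|\pi(g_l)y-y|^2\ge c_2|y|^2$ for every vector $y$ in every orthogonal representation $\pi$ that has no nonzero invariant vector.
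\end{fact}

\begin{lemma}\label{lem:sub}
There are an integer $J$, a rational $\eta_0>0$, and an algorithm that maps each Turing machine to an integer $N$ and $J$ triples as above, such that:
\begin{enumerate}
\item if the machine halts, there are split projections with arbitrarily small defect;
\item otherwise $\dfc(P)\ge\eta_0$ for every $d$ and every projection $P$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
\emph{Construction.} Let $\mathcal E$ be the edge multiset given by Fact~\ref{fact:cm}. For an edge $e$, let $x(e,0)$ and $x(e,1)$ be its endpoints, and let $x(e,2)$ be a new vertex used only by $e$. Put $\Omega=\mathcal E\times\mathbb Z_3\times\mathbb Z_3$, with elements $(e,i,c)$. Let $\rho$ and $\tau$ be the cyclic shifts of $i$ and of $c$, respectively. A \emph{class} is the set of elements with given values of $x(e,i)$ and $c$. Let $\sigma_1,\dots,\sigma_D$ permute each class as in Fact~\ref{fact:exp}.

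Give each $\omega\in\Omega$ its own odd prime $p_\omega$. The group $\mathrm{SL}_3(\mathbb Z)$ acts on the odd real functions on $\mathbb F_{p_\omega}^3$ by signed permutation matrices. Let $\pi_\omega$ be a direct sum of copies of this representation, where the multiplicities are chosen so that all $\pi_\omega$ have the same dimension $n_0$.

For $\omega\ne\omega'$, no nonzero matrix $B$ satisfies $\pi_\omega(g)B\pi_{\omega'}(g)^{\mathsf T}=B$ for all $g$. Indeed, the matrices $g$ congruent to the identity modulo $p_{\omega'}$ map onto $\mathrm{SL}_3(\mathbb F_{p_\omega})$. This group is transitive on nonzero vectors, so it fixes no nonzero odd function.

Take $\R^N=\R^\Omega\otimes\R^{n_0}$, and let $\rho,\tau,\sigma_l$ act on the first factor. Put $U_l=\bigoplus_\omega\pi_\omega(g_l)$. The $J=D+8$ triples are
\[
(\Id,\rho,\rho^2),\quad(\Id,\tau,\tau^2),\quad(V,\tau,\tau^2),
\]
where $V$ ranges over $\sigma_1,\dots,\sigma_D,U_1,\dots,U_6$.

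\emph{Halting case.} Take an operator colouring with error $\eta$. Regard the complex space as a real space, and take the direct sum over the three cyclic relabellings of the colours. The error is unchanged, and every $F_{x,c}$ is now a real projection of rank $d/3$.

For a new vertex $z=x(e,2)$ with $e=xy$, choose $F_{z,c}$ of rank $d/3$ orthogonal to both $F_{x,c}$ and $F_{y,c}$. Then $B_{e,c}=F_{x,c}+F_{y,c}+F_{z,c}-\Id$ satisfies
\[
\|B_{e,c}\|_2^2=2\tr(F_{x,c}F_{y,c}),\qquad\sum_cF_{z,c}-\Id=\sum_cB_{e,c}.
\]
The split projection $P=\bigoplus_{(e,i,c)}\Id_{n_0}\otimes F_{x(e,i),c}$ commutes with every $V$. Hence $\dfc(P)=O(\sqrt\eta)$.

\emph{Non-halting case.} Let $\dfc(P)=\eta$. Comparing $(V,\tau,\tau^2)$ with $(\Id,\tau,\tau^2)$ gives $\|VPV^{\mathsf T}-P\|_2\le2\eta$ for each $V$.

View $P$ as a block matrix indexed by $\Omega$. Conjugation by any $V$ preserves both the diagonal and the off-diagonal part. Conjugation by $\bigoplus_\omega\pi_\omega$ has no invariant vector among off-diagonal matrices, so by Fact~\ref{fact:T} the off-diagonal part of $P$ has norm $O(\eta)$. By Fact~\ref{fact:exp}, the diagonal part is within $O(\eta)$ of the matrix $\bar P$ obtained by averaging the diagonal blocks over each class.

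By \eqref{eq:round}, the projection $[\bar P]$ is within $O(\eta)$ of $P$, so its defect is $O(\eta)$. Its blocks are projections $P_{x,c}$ that depend only on the class. Therefore the quantities
\[
\Big\|\sum_cP_{x(e,i),c}-\Id\Big\|_2,\qquad\Big\|\sum_iP_{x(e,i),c}-\Id\Big\|_2
\]
have averages $O(\eta)$, over $(e,i)$ and over $(e,c)$ respectively.

Now suppose that three projections satisfy $\|P_1+P_2+P_3-\Id\|_2=\gamma$. Pairing this matrix with $P_1$ gives $\|P_1P_2\|_2^2=\tr(P_1P_2)\le\gamma$. Put
\[
F_1=P_1,\quad F_2=[(\Id-P_1)P_2(\Id-P_1)],\quad F_3=\Id-F_1-F_2 .
\]
These are projections with sum $\Id$, and \eqref{eq:round} gives $\|F_c-P_c\|_2=O(\sqrt\gamma)$. Apply this rounding at each original vertex, and apply the bound on $\tr(P_1P_2)$ at each edge and colour. The result is an operator colouring with error $O(\eta)$. By Fact~\ref{fact:cm}, $\eta$ is bounded below by a positive absolute constant.
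\end{IEEEproof}

\subsection{The Network}

Let $G$ be an even perfect square divisible by $J$, and let $K=3G\ge16$. The value of $G$ is an absolute constant, which is fixed at the end of Section~IV. There are users $0,1,\dots,K$, each with $N$ antennas. Users $1,\dots,K$ are divided into $G$ groups of three, and the members of group $g$ are written $(g,1),(g,2),(g,3)$. Each group is given a type $j(g)\in\{1,\dots,J\}$, with all types used equally often. The received signals are
\begin{align}
Y_g&=\sqrt3\sum_{i=1}^3A_{j(g)i}X_{(g,i)}+Z_g,\quad g=1,\dots,G,\label{eq:Yg}\\
Y_0&=X_0+\frac1{\sqrt K}\sum_{k=1}^KX_k+Z_0 .\label{eq:Y0}
\end{align}
User $0$ has power $2N/3$, and each other user has power $N/3$. Absorbing the factor $\sqrt3$ into $X_1,\dots,X_K$ makes every gain equal to $0$, $\pm1$ or $1/(3\sqrt G)$, and hence rational. Note that $T=(K+1)N$.

In setting (C), one base-station observes $Y_1,\dots,Y_G$ and has unlimited backhaul. The other observes $Y_0$ and has $N/3$ bits of backhaul.

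In setting (A), each transmit antenna is a separate user with a $1/N$ share of the power, and each receive antenna is a separate base-station. The antennas of $Y_1,\dots,Y_G$ have one bit of backhaul each, and those of $Y_0$ have $\frac13$ bit each. Idle base-stations, with zero gains and zero backhaul, are added until there are $T$ in all. The total backhaul is $GN+N/3=T/3$ bits. Setting (B) has the same terminals and the same total.

In (A) and (B), $\Cs\le T/3$ because of the total backhaul. In (C) the same bound holds, because each $Y_g$ carries at most $N$ bits.

\subsection{Achievability by Per-Base-Station Decoding}

\begin{lemma}\label{lem:ach}
If there are split projections with arbitrarily small defect, then $\Cs=T/3$ bits in all three settings.
\end{lemma}

\begin{IEEEproof}
It suffices to treat (A), since a code for (A) is also a code for (B) and (C). Let $P=\bigoplus_aP_a$ be split with defect $\eta$, and treat $d$ channel uses as one vector symbol. Antenna $a$ of each user $k\ge1$ uses a Gaussian codebook with covariance $P_a$. Antenna $a$ of user $0$ uses covariance $\Id-P_a$. The power constraints are met.

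Receive antenna $a$ of $Y_0$ projects onto the range of $\Id-P_a$. This removes all interference and leaves a fraction $\frac23$ of the dimensions at unit signal-to-noise ratio, which supports $\frac13$ bit per channel use.

Each receive antenna of $Y_g$ hears three transmit antennas. Their covariances have a sum $B$ with $\|B-\Id\|_2\le\sqrt N\eta$. Decoding the one with covariance $P_a$, while treating the other two as noise, supports the rate
\[
\tfrac12\tr\log_2(\Id+3B)-\tfrac12\tr\log_2\big(\Id+3(B-P_a)\big).
\]
The first term tends to $1$ as $\eta\to0$. The matrix $B-P_a$ has rank at most $2d/3$ and normalized trace $\frac23$, so by concavity the second term is at most $\frac23$.

Thus every transmit antenna can use any rate below $\frac13$ bit. The base-stations forward the decoded messages, which fit on their backhaul links.
\end{IEEEproof}

\section{Converse for Arbitrary Codes}

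Over $n$ channel uses, each signal in \eqref{eq:Yg} and \eqref{eq:Y0} is a vector in $\R^\nu=\R^N\otimes\R^n$, where $\nu=Nn$. For random vectors in $\R^\nu$, write $\langle A,B\rangle=\E[A^{\mathsf T}B]/\nu$ and $\|A\|^2=\langle A,A\rangle$. For a finitely supported $X$ and an independent standard Gaussian $Z$, define
\begin{align*}
\phi_X(u)&=\tfrac1\nu I(X;\sqrt uX+Z),\\
m_X(u)&=\|X-\E[X\mid\sqrt uX+Z]\|^2 .
\end{align*}
By \cite{GSV}, $\phi_X'=m_X/2$. Since $m_X$ is nonincreasing, $\phi_X$ is concave. Linear estimation gives $m_X(u)\le q/(1+uq)$ whenever $\|X\|^2\le q$.

If $X_1,\dots,X_l$ are independent and $S=l^{-1/2}\sum_kX_k$, then
\begin{equation}\label{eq:stam}
m_S(u)\ge\frac1l\sum_km_{X_k}(u).
\end{equation}
This is because the observation $\sqrt uS+Z$ can be formed from the $l$ separate observations $\sqrt uX_k+Z_k$. The signals in Lemma~\ref{lem:ach} are Gaussian on one third of the space, and their curves are
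\[
\phi_*(u)=\tfrac16\log(1+u),\qquad m_*(u)=\frac1{3(1+u)} .
\]

\subsection{An Efficient Base-Station Ignores Weak Users}

If a base-station sends the index $M$ and $X$ denotes all channel inputs, then $H(M|X)$ is the part of its backhaul that is spent on describing noise. The next two lemmas show what a small value of this quantity implies.

\begin{lemma}[Liu and \"Ozg\"ur \cite{LO}]\label{lem:rhc}
Let $M=f(A+Z)$ take finitely many values, where $A$ is finitely supported, $Z$ and $Z'$ are standard Gaussian, and $A,Z,Z'$ are independent. Then
\[
H(M\mid A+Z'/\sqrt2)\le2H(M|A).
\]
\end{lemma}

\begin{IEEEproof}
Let $w(i|y)=\Pr\{f(y+Z/\sqrt2)=i\}$. Borell's reverse hypercontractive inequality \cite{Bor}, applied to the indicator of $\{z:f(a+z)=i\}$, gives
\[
\E\log w(i\mid a+Z'/\sqrt2)\ge2\log\Pr\{M=i\mid A=a\}.
\]
Average over $(a,i)$, and bound the conditional entropy by the cross-entropy with respect to $w$.
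\end{IEEEproof}

\begin{lemma}\label{lem:weak}
Let $X=(X_0,\dots,X_K)$ have independent finitely supported components, with $K\ge16$ and $\|X_k\|^2\le\frac13$ for $k\ge1$. Let $M$ be a finite-valued function of $Y_0$ in \eqref{eq:Y0}, and put $r=H(M|X)/\nu$. Suppose that
\[
\frac1K\sum_{k=1}^K\phi_{X_k}(v)\ge\phi_*(v)-\frac1K\quad\text{at }v=K^{-1/2}.
\]
Then
\begin{equation}
\tfrac1\nu I(X_1,\dots,X_K;M\mid X_0)\le2Kr+5K^{-1/2}.
\end{equation}
\end{lemma}

\begin{IEEEproof}
Let $X_{-k}$ denote all inputs other than $X_k$, including $X_0$, and put $h_k=I(X_k;M|X_{-k})/\nu$. By the chain rule and independence, the left side is at most $\sum_{k\ge1}h_k$.

Fix $k\ge1$, and let $V_s=\sqrt sX_k+Z'$ with fresh noise $Z'$. The function $\chi(s)=I(X_k;V_s|M,X_{-k})/\nu$ is concave and vanishes at $0$. Since $M$ and $V_s$ are independent given $X$,
\begin{align*}
\phi_{X_k}(s)-\chi(s)&=\tfrac1\nu I(M;V_s|X_{-k})\\
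&=h_k-\tfrac1\nu I(X_k;M|V_s,X_{-k}).
\end{align*}
In particular, $\chi(v)\ge\phi_{X_k}(v)-h_k$.

Now take $u=2/K$. Then $V_u/\sqrt2=X_k/\sqrt K+Z'/\sqrt2$. Lemma~\ref{lem:rhc}, applied conditionally on $X_{-k}$, gives $H(M|V_u,X_{-k})\le2H(M|X)$, that is, $I(X_k;M|V_u,X_{-k})\le\nu r$. Using $\phi_{X_k}(u)\le u/6$ and $\chi(u)\ge(u/v)\chi(v)$, we obtain
\[
h_k-r\le\phi_{X_k}(u)-\chi(u)\le\frac u6-\frac uv\big(\phi_{X_k}(v)-h_k\big).
\]
Since $u/v\le\frac12$, it follows that
\[
\frac{h_k}2\le r+\frac2K\Big(\frac16-\frac{\phi_{X_k}(v)}v\Big).
\]
Sum over $k$, and use the hypothesis together with $\phi_*(v)\ge v/6-v^2/12$. This gives
\[
\frac12\sum_kh_k\le Kr+2\Big(\frac v{12}+\frac1{Kv}\Big)=Kr+\frac{13}6K^{-1/2}.
\]
\end{IEEEproof}

The weak users together may contribute a constant amount of information per dimension to $Y_0$. Lemma~\ref{lem:weak} says that almost none of it can be forwarded without also forwarding noise. In particular, their codewords cannot be arranged so that a useful modulo sum is decodable.

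\subsection{Aligned Codewords Occupy a Subspace}

Let $X$ and $X'$ be independent, zero-mean and finitely supported, with $q=\|X\|^2\le\frac13$ and $q'=\|X'\|^2\le\frac13$. Put $\bar X=(X+X')/\sqrt2$, and define
\begin{align}
\alpha(u)&=2m_{\bar X}(u)-m_X(u)-m_{X'}(u),\\
\beta(u)&=4(1+u)^2m_{\bar X}(u)+2(q+q')\nonumber\\
&\quad-(2+u)^2\big(m_X(\tfrac u2)+m_{X'}(\tfrac u2)\big).\label{eq:beta}
\end{align}
Both expressions vanish if all three curves equal $m_*$ and $q=q'=\frac13$.

\begin{lemma}\label{lem:rigid}
For every $u>0$, $\alpha(u)\ge0$ and $\beta(u)\ge0$. Moreover, for each $u\in[\frac12,1]$ there is a projection $P_X$, depending only on $u$ and the law of $X$, such that
\[
\|P_X-P_{X'}\|_2=O(\kappa),\qquad\|\operatorname{Cov}(X)-P_X\|_1=O(\kappa),
\]
where $\kappa^2=\alpha(u)+\beta(u)$.
\end{lemma}

\begin{IEEEproof}
The symbols $Y_i$ and $Z_i$ are local to this proof. Put $t=1/u$. Let $Z_1,Z_2\sim\mathcal N(0,t\Id)$ be independent of each other and of $(X,X')$, and let $Z=Z_1+Z_2$. Consider the following observations, noise estimates and statistics:
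\[
\begin{array}{lll}
Y=X+X'+Z,&\hat Z=\E[Z|Y],&b=(1+u)\hat Z-Y,\\
Y_1=X+Z_1,&\hat Z_1=\E[Z_1|Y_1],&b_1=(1+u)\hat Z_1-Y_1,\\
Y_3=X+Z,&\hat Z_3=\E[Z|Y_3],&b_3=(2+u)\hat Z_3-2Y_3 .
\end{array}
\]
Define $Y_2,\hat Z_2,b_2$ like $Y_1,\hat Z_1,b_1$, with $(X',Z_2)$ in place of $(X,Z_1)$. Define $Y_4,\hat Z_4,b_4$ like $Y_3,\hat Z_3,b_3$, with $X'$ in place of $X$. All these vectors have zero mean, and
\begin{gather*}
\|\hat Z\|^2=2t-2m_{\bar X}(u),\qquad\|\hat Z_1\|^2=t-m_X(u),\\
\|\hat Z_3\|^2=2t-m_X(u/2).
\end{gather*}

\emph{Step 1: two identities.} Since $\hat Z=\E[\hat Z_1+\hat Z_2|Y]$, Pythagoras' theorem gives
\begin{equation}\label{eq:id1}
\|b-b_1-b_2\|^2=(1+u)^2\alpha(u).
\end{equation}
Next, $\hat Z_3=\E[Z|Y_3,X']$ and $Y=Y_3+X'$. Hence $\langle\hat Z,\hat Z_3\rangle=\|\hat Z\|^2$ and $\langle Y,\hat Z_3\rangle=2t$, and likewise for $\hat Z_4$. Also $Y_3+Y_4=Y+Z$, so $\langle\hat Z,Y_3+Y_4\rangle=2t+\|\hat Z\|^2$. These relations give
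\begin{align*}
\|b\|^2&=(1+u)^2\|\hat Z\|^2-2t-4+q+q',\\
\|b_3\|^2&=(2+u)^2\|\hat Z_3\|^2-8t-8+4q,\\
\langle b,b_3+b_4\rangle&=2(1+u)^2\|\hat Z\|^2-4t-8+2(q+q').
\end{align*}
Combining them with the corresponding formula for $\|b_4\|^2$ yields
\begin{equation}\label{eq:id2}
\|b-b_3\|^2+\|b-b_4\|^2=\beta(u).
\end{equation}
This proves the nonnegativity. From now on $u\in[\frac12,1]$. Note that $\kappa=O(1)$.

\emph{Step 2: the statistics are nearly linear in the noise.} The vector $b_3$ is a function of $(X,Z)$, and $b_4$ is a function of $(X',Z)$. Put $f(Z)=\E[b_4|Z]$. Then $b_3-f(Z)=\E[b_3-b_4|X,Z]$, which has norm $O(\kappa)$ by \eqref{eq:id2}. Together with \eqref{eq:id1} and \eqref{eq:id2}, this gives
\begin{equation}\label{eq:add}
\|f(Z)-b_1-b_2\|=O(\kappa).
\end{equation}
Conditioning on $(Z_1,Z_2)$ shows that $f(Z)$ is within $O(\kappa)$ of a function of $Z_1$ plus a function of $Z_2$. The best approximation of that form is $\E[f|Z_1]+\E[f|Z_2]$.

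Let $f=\sum_{l\ge1}f_l$ be the Hermite expansion by degree. Mehler's formula gives $\|\E[f|Z_i]\|^2=\sum_l2^{-l}\|f_l\|^2$. Therefore
\[
\sum_{l\ge2}(1-2^{1-l})\|f_l\|^2=O(\kappa^2),
\]
so $f(Z)$ is within $O(\kappa)$ of its linear part $\Lambda Z$. Substitute this in \eqref{eq:add}. The vectors $b_1-\Lambda Z_1$ and $b_2-\Lambda Z_2$ are independent with zero mean, so
\begin{equation}\label{eq:lin}
\|b_1-\Lambda Z_1\|^2+\|b_2-\Lambda Z_2\|^2=O(\kappa^2).
\end{equation}

\emph{Step 3: the linear map determines a projection.} Let $Q=\operatorname{Cov}(X)$. Let $\Gamma$ be the covariance of $X-\E[X|Y_1]$, and put $\Pi=(1+u)\Gamma$. Direct calculation gives
\[
\E[b_1Z_1^{\mathsf T}]=\Id-\Pi,\qquad\|b_1\|^2=u+q-(1+u)\tr\Pi .
\]
Thus the best linear approximation of $b_1$ in terms of $Z_1$ is $u(\Id-\Pi)Z_1$, and
\begin{equation}\label{eq:split}
\|b_1-\Lambda Z_1\|^2=\tr W+t\|u(\Id-\Pi)-\Lambda\|_2^2,
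\end{equation}
where $W=Q-(1-u)\Pi-u\Pi^2$.

Comparison with the linear estimator gives $\Gamma\preceq t\Id-t^2(Q+t\Id)^{-1}$. So the spectrum of $\Pi$ lies in $[0,1+t)\subseteq[0,3)$, and $Q\succeq\Pi\big(\Id+u(\Id-\Pi)\big)^{-1}$. For $\lambda\in[0,1+t)$,
\[
\frac{\lambda}{1+u(1-\lambda)}-(1-u)\lambda-u\lambda^2=\frac{u^2\lambda(1-\lambda)^2}{1+u(1-\lambda)} .
\]
It follows that $W\succeq\frac18\Pi(\Id-\Pi)^2\succeq0$. By \eqref{eq:lin} and \eqref{eq:split}, both $\|W\|_1$ and $\tr\Pi(\Id-\Pi)^2$ are $O(\kappa^2)$.

Set $P_X=[\Pi]$. The squared distance from any $\lambda\ge0$ to $\{0,1\}$ is at most $2\lambda(1-\lambda)^2$, so $\|\Pi-P_X\|_2=O(\kappa)$. Since the spectrum of $\Pi$ is bounded, $(1-u)\Pi+u\Pi^2$ is also within $O(\kappa)$ of $P_X$. Hence $\|Q-P_X\|_1=O(\kappa)$.

Finally, \eqref{eq:lin} and \eqref{eq:split} show that $\Pi$ is within $O(\kappa)$ of $\Id-\Lambda/u$. The same argument applies to $X'$ with the same $\Lambda$, so $\|P_X-P_{X'}\|_2=O(\kappa)$.
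\end{IEEEproof}

\subsection{From Codes to Subspaces}

Let $\mathbf M$ denote everything that reaches the central processor. The target rate of $T/3$ bits equals $NR_*$ nats, where $R_*=(G+\frac13)\log2$.

\begin{theo}\label{thm:conv}
In any of the three settings, suppose that a code of length $n$ satisfies
\begin{equation}\label{eq:hyp}
\tfrac1\nu I(X;\mathbf M)\ge R_*-K^{-2}.
\end{equation}
Then there is a projection $P$ on $\R^N\otimes\R^n$ with $\dfc(P)=O(K^{-1/8})$.
\end{theo}

\begin{IEEEproof}
In every setting, the vectors $X_0,\dots,X_K$ are independent and finitely supported. They satisfy $\|X_0\|^2\le\frac23$ and $\|X_k\|^2\le\frac13$ for $k\ge1$. We may subtract their means, because the base-stations can add known offsets back. Put $\epsilon=K^{-1/2}$.

Let $M$ be the index, or the collection of indices, computed from $Y_0$, and let $r=H(M|X)/\nu$. Write
\[
S_g=\sum_iA_{j(g)i}X_{(g,i)},\qquad s_g=\log2-\phi_{S_g}(3)\ge0 .
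\]
Let $\bar\phi_1,\bar m_1$ be the averages of the curves of $X_k$ over $1\le k\le K$. Let $\bar\phi_2,\bar m_2$ be the averages of the curves of $(X_k+X_l)/\sqrt2$ over all pairs $1\le k<l\le K$.

\emph{Step 1: little is wasted.} The received signals are conditionally independent given $X$, so
\begin{equation}\label{eq:sum}
\tfrac1\nu I(X;\mathbf M)\le G\log2-\sum_gs_g+\tfrac1\nu I(X;M).
\end{equation}
With \eqref{eq:hyp}, this gives
\begin{equation}\label{eq:M}
\tfrac1\nu I(X;M)\ge\tfrac13\log2+\sum_gs_g-K^{-2}.
\end{equation}
The left side is at most $I(X;Y_0)/\nu\le\frac12\log2$. Hence $\sum_gs_g\le1$.

In (A) and (B), $I(X;\mathbf M)=H(\mathbf M)-H(\mathbf M|X)\le\nu(R_*-r)$. In (C), the same bound follows from \eqref{eq:sum} and $I(X;M)/\nu\le\frac13\log2-r$. Thus $r\le K^{-2}$ in all cases.

\emph{Step 2: a lower bound from the groups.} Since $\|S_g\|^2\le1$, the function $\frac12\log(1+u)-\phi_{S_g}(u)$ is nondecreasing. It is therefore at most $s_g$ on $[0,3]$. By the chain rule and independence, $\phi_{S_g}\le\sum_i\phi_{X_{(g,i)}}$. Summing over $g$ gives
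\begin{equation}\label{eq:low}
\psi(u):=\bar\phi_1(u)-\phi_*(u)\ge-1/K,\qquad0\le u\le3 .
\end{equation}

\emph{Step 3: an upper bound from the limited link.} By \eqref{eq:low} and $r\le K^{-2}$, Lemma~\ref{lem:weak} applies. With $S=K^{-1/2}\sum_{k\ge1}X_k$, it gives
\[
\tfrac1\nu I(X;M)\le\tfrac1\nu I(X_0;Y_0)+O(\epsilon)\le\tfrac12\log2-\phi_S(1)+O(\epsilon).
\]
Comparison with \eqref{eq:M} shows that $\phi_S(1)\le\phi_*(1)+O(\epsilon)$.

Apply \eqref{eq:stam} to the $K/2$ normalized pair sums of a perfect matching of the users, and average over all matchings. This gives $m_S\ge\bar m_2$, and therefore
\begin{equation}\label{eq:up}
\bar\phi_2(1)\le\phi_*(1)+O(\epsilon).
\end{equation}

\emph{Step 4: most pairs are aligned.} Let $\bar\alpha$ and $\bar\beta$ be the averages of $\alpha$ and $\beta$ over all pairs. By \eqref{eq:low} and \eqref{eq:up},
\[
\int_0^1\bar\alpha(u)\,du=4\big(\bar\phi_2(1)-\bar\phi_1(1)\big)=O(\epsilon).
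\]
Expression \eqref{eq:beta} vanishes for the curve $m_*$ with powers $\frac13$. Subtracting this identity gives
\[
\frac{\bar\beta(u)}{4(1+u)^2}\le\bar m_2(u)-m_*(u)-w(u)\psi'(u/2),
\]
where $w(u)=(2+u)^2/(1+u)^2$. The function $w$ is decreasing, with $w(0)=4$. Integration by parts and \eqref{eq:low} give
\begin{multline*}
\int_0^1w(u)\psi'(\tfrac u2)\,du\\
=2w(1)\psi(\tfrac12)+2\int_0^1|w'(u)|\psi(\tfrac u2)\,du\ge-\frac8K .
\end{multline*}
Together with \eqref{eq:up}, this shows that $\int_0^1\bar\beta(u)\,du=O(\epsilon)$.

Both integrands are nonnegative, so there is a $u\in[\frac12,1]$ with $\bar\alpha(u)+\bar\beta(u)=O(\epsilon)$. Apply Lemma~\ref{lem:rigid} at this $u$, and use Jensen's inequality. The average of $\|P_{X_k}-P_{X_l}\|_2$ over pairs is $O(\sqrt\epsilon)$. So is the average of $\|Q_k-P_{X_k}\|_1$ over users, where $Q_k=\operatorname{Cov}(X_k)$. Hence some choice $P=P_{X_l}$ satisfies
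\begin{equation}\label{eq:P}
\frac1K\sum_{k=1}^K\|Q_k-P\|_1=O(\sqrt\epsilon).
\end{equation}

\emph{Step 5: the groups fill their spaces.} The covariance of $S_g$ is $\Sigma_g=\sum_iA_{j(g)i}Q_{(g,i)}A_{j(g)i}^{\mathsf T}$. It satisfies $\tr\Sigma_g\le1$ and
\[
\log2-s_g\le\tfrac12\tr\log(\Id+3\Sigma_g).
\]
Thus $\tr\theta(\Sigma_g)\le s_g$, where
\[
\theta(\lambda)=\log2+\tfrac38(\lambda-1)-\tfrac12\log(1+3\lambda).
\]
The function $\theta$ is strictly convex on $[0,\infty)$, with $\theta(1)=\theta'(1)=0$. It is at least a positive constant times $\min\{(\lambda-1)^2,|\lambda-1|\}$. Since $s_g\le1$, it follows that $\|\Sigma_g-\Id\|_1=O(\sqrt{s_g})$. The average of this bound over $g$ is $O(\epsilon)$.

Each type accounts for a fraction $1/J$ of the groups, and $J$ is an absolute constant. Averaging over the groups of type $j$ and using \eqref{eq:P} gives
\[
\Big\|\sum_iA_{ji}PA_{ji}^{\mathsf T}-\Id\Big\|_1=O(\sqrt\epsilon)\quad\text{for every }j.
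\]
This matrix has operator norm at most $2$, so its norm $\|\cdot\|_2$ is $O(\epsilon^{1/4})=O(K^{-1/8})$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
Choose $G$ so large that the defect in Theorem~\ref{thm:conv} is less than $\eta_0$. This choice does not depend on the Turing machine. Put $\delta=1/(K^2(K+1))$, and apply the construction of Section~III-B to the triples of Lemma~\ref{lem:sub}.

If the machine halts, Lemma~\ref{lem:ach} gives $\Cs=T/3$. If it does not halt, no code satisfies \eqref{eq:hyp}. Every code then has $I(X;\mathbf M)/n\le(\frac13-\delta)T$ bits, and Fano's inequality gives the same bound on $\Cs$.
\end{IEEEproof}

\section{Implications for Capacity Bounds}

\begin{coro}\label{cor:gap}
In none of the three settings is there an algorithm that approximates $\Cs$ to within $\delta T/3$ bits on all networks. Moreover, for any algorithmically enumerable collection of valid outer bounds, there is a network with $\Cs\le(\frac13-\delta)T$ on which none of them is below $T/3$.
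\end{coro}

\begin{IEEEproof}
Such an approximation would decide the halting problem. For the second claim, an enumerable collection is one whose values on a given network can be listed and computed to any precision. If the claim were false, searching for a bound below $T/3$ would enumerate the non-halting machines, which is impossible.
\end{IEEEproof}

In setting (A), the cut-set bound is computable and lies within $L/2$ bits of $\Cs$ \cite{GHK}. Hence the smallest worst-case error that a computable formula can have is of order exactly $L$. In particular, no single-letter or finite-letter characterization that can be evaluated to arbitrary precision exists. In setting (B), the same obstruction applies to the sum capacity under the optimal backhaul allocation.

The obstruction can also be expressed in terms of block length.

\begin{coro}
In each setting, and for every computable function $f$, there is a network with $\Cs=T/3$ on which every code of length $n\le f(T)$ has $I(X;\mathbf M)/n\le(\frac13-\delta)T$ bits.
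\end{coro}

\begin{IEEEproof}
Suppose not. By Theorem~\ref{thm:conv}, every halting machine would then admit a projection with defect below $\eta_0$ and $d\le f(T)$. A non-halting machine admits none. For fixed $d$, the existence of such a projection is a first-order statement about real numbers, which is decidable by Tarski's theorem. The halting problem would therefore be decidable.
\end{IEEEproof}

On these networks the capacity is approached by zero-forcing and local decoding, but only over symbol extensions whose length has no computable bound.

\section{Conclusion}

This paper shows that the sum capacity of the Gaussian uplink with limited backhaul is uncomputable, even to within a small constant per antenna. Two base-stations, one limited link and a fixed number of users are enough. For the general single-antenna model, a constant gap per cell is therefore the strongest form of computable capacity result, and only the constant can be improved.

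The theorem concerns families in which the number of antennas or cells is unbounded. The constants $K$ and $1/\delta$ are large and have not been evaluated. The theorem does not settle small networks or special topologies such as the Wyner model, where an exact formula may still exist.

\end{document}
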